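\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\bn}{\mathbf n}
\newcommand{\bk}{\mathbf k}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Maximal iterated Galois groups at almost every level]{Roth's lemma implies maximal iterated Galois groups at almost every level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
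Let $K$ be a number field and let $\varphi\in K[x]$ have degree $d>1$. Suppose that $0$ is a wandering critical point of $\varphi$ and is not postcritical. We prove unconditionally that $\varphi^n(0)$ has a primitive prime divisor of odd multiplicity for all but $O(N^{1/2+\epsilon})$ of the integers $n\le N$. Moreover, only finitely many exceptional $n$ have any given number of distinct prime factors. As an application, for every integer $a\neq 0,-1,-2$, the tower of splitting fields of the iterates of $x^2+a$ has the largest possible degree at all but $O(N^{1/2+\epsilon})$ of its first $N$ steps. The same is true for eventually stable, postcritically infinite polynomials $x^d+c$ over any number field.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, let $\varphi\in K[x]$ have degree $d>1$, and write $\varphi^n$ for its $n$-th iterate. A prime $\fp$ of $K$ is a {\bf primitive prime divisor} of $\varphi^n(0)$ if $v_\fp(\varphi^n(0))>0$ and $v_\fp(\varphi^m(0))\le 0$ for $0<m<n$. The existence of such primes in orbits has been studied by many authors; see \cite{IS}, and see \cite{Rice, DH, Krieger} for the case where $0$ is a critical point. For the Galois theory of iterates, existence is not enough. To show that the splitting field of the $n$-th iterate of $x^2+a$ is as large as possible over the preceding one, one wants a primitive prime divisor of \emph{odd multiplicity}.

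Boston and Jones \cite[Conjecture 4.5]{BJ} conjectured that, for quadratic polynomials, such a prime exists for all large $n$. Gratton, Nguyen, and Tucker \cite{GNT} derived this from the $abc$-conjecture, and so obtained a conditional analog of Serre's open image theorem for $x^2+a$ \cite[Proposition 6.1]{GNT}. Further conditional results appear in \cite{Hindes, BT, Looper}, and \cite{JonesSurvey} surveys the problem.

Two unconditional methods have been used for $x^2+a$. The first, due to Odoni \cite{Odoni} and Stoll \cite{Stoll}, finds congruence obstructions. It handles all levels at once, but only for suitable $a$. After work of Li \cite{Li}, Stoll \cite{Stoll26} has extended it to half of the rational parameters outside a short interval. In the other residue classes the argument breaks down, apart from some special families; the standard open case is $x^2+3$. The second method, due to Jones \cite{Jones} and extended to $x^d+c$ in \cite{HJM}, uses Siegel's theorem. It needs no congruence condition, but it relies on the non-primitive part of $\varphi^n(0)$ staying bounded, as it does when $n$ is prime.

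In this paper we give a third method. It needs neither a congruence condition nor a conjecture, and it reaches almost every $n$.

We will say that a set $E$ of positive integers is {\bf sparse} if
\begin{enumerate}
\item[(i)] for every $\epsilon>0$, we have $\#\{n\in E : n\le N\}=O(N^{1/2+\epsilon})$; and
\item[(ii)] for every $s$, only finitely many $n\in E$ have at most $s$ distinct prime factors.
\end{enumerate}
A finite union of sparse sets is sparse. A point is {\bf wandering} if its orbit is infinite. It is {\bf postcritical} if it is the image of a critical point under some $\varphi^i$ with $i\geq 1$. Following \cite{GNT}, we call $\varphi$ {\bf dynamically ramified} over $\alpha$ if only finitely many points occur as simple roots of the polynomials $\varphi^n(x)-\alpha$. This can happen only when $\alpha$ is postcritical.

\begin{theorem}\label{main1}
Let $K$ be a number field and let $\varphi\in K[x]$ have degree $d>1$. Suppose that $0$ is a wandering critical point over which $\varphi$ is not dynamically ramified. Let $\ell$ be a prime number. Then for all $n$ outside a sparse set, $\varphi^n(0)$ has a primitive prime divisor $\fp$ with $\ell\nmid v_\fp(\varphi^n(0))$.
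\end{theorem}

Theorem~\ref{main1} follows from a result about arbitrary wandering points. The {\bf dynatomic values} of $\varphi$ at such a point $\alpha$ are
\[ \Phi_n(\alpha)=\prod_{e\mid n}(\varphi^e(\alpha)-\alpha)^{\mu(n/e)}. \]

\begin{theorem}\label{main2}
Let $K$ be a number field, let $\varphi\in K[x]$ have degree $d>1$, and let $\alpha\in K$ be a wandering point over which $\varphi$ is not dynamically ramified. Let $\ell$ be a prime number and let $S$ be a finite set of primes of $K$. Then for all $n$ outside a sparse set, there is a prime $\fp\notin S$ with $\ell\nmid v_\fp(\Phi_n(\alpha))$.
\end{theorem}

Some hypothesis on ramification is needed. If $\varphi(x)=x^2+c$ and $\alpha=c$, then every $\varphi^e(\alpha)-\alpha$ is a square.

Now let $\varphi(x)=x^d+c$ with $c\ne0$, and let $K_n$ be the splitting field of $\varphi^n$ over $K$. For $n\geq2$, Kummer theory embeds $\Gal(K_n/K_{n-1})$ in $(\bZ/d\bZ)^{d^{n-1}}$. One calls $\varphi$ {\bf eventually stable} if the number of irreducible factors of $\varphi^n$ over $K$ is bounded \cite{JL}. When $0$ is wandering, this holds automatically unless $1/c$ is an algebraic integer (see Lemma~\ref{stable}).

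\begin{theorem}\label{main3}
Let $K$ be a number field and let $\varphi(x)=x^d+c\in K[x]$, with $d>1$. Suppose that $0$ is wandering and that $\varphi$ is eventually stable. Then
\[ \Gal(K_n/K_{n-1})\cong(\bZ/d\bZ)^{d^{n-1}} \]
for all $n$ outside a sparse set.
\end{theorem}

\begin{cor}\label{cor1}
Let $a\neq0,-1,-2$ be an integer, and let $K_n$ be the splitting field over $\bQ$ of the $n$-th iterate of $x^2+a$. Then $[K_n:K_{n-1}]=2^{2^{n-1}}$ for all $n$ outside a sparse set.
\end{cor}

The three excluded values are those for which $0$ is preperiodic. We know of no earlier unconditional result giving maximality on a set of levels of density one for every remaining $a$.

The strategy is as follows. Suppose that $\Phi_n(\alpha)$ generates the $\ell$-th power of an ideal away from $S$. Then essentially the same is true of $\Phi_n(\gamma)$ for each $\gamma\in\varphi^{-j}(\alpha)$. Given many such $n$, we can form products in which the units and ideal classes cancel, leaving exact $\ell$-th powers. In this way a large number of radical functions in many variables take values in one fixed field, at a point whose coordinates lie in the orbit of $\alpha$. When the functions greatly outnumber the places of that field above a place where the orbit escapes, Runge's method gives an auxiliary function that must vanish to high order at the point. Roth's lemma forbids this, because distant terms of an orbit have very different heights. Finally, a counting argument shows that any set which is not sparse supplies products whose terms are far enough apart.

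The ingredients have classical sources. The passage to $K(\gamma)$ is the descent that Siegel used for hyperelliptic equations. The comparison between places and branches at infinity is Runge's (see \cite[Section 9.6]{BG}). Using one large solution to exclude a much larger one is the Thue--Siegel principle \cite{Bombieri}, familiar also from simultaneous Pell equations \cite{Bennett}. We also mention \cite[Lemma 3.6]{OST}, where effective bounds for integral points rule out square products of orbit terms with indices in a window $[N,N+O(\log N)]$. In our problem the indices are the divisors of $n$, and they lie in no short window.

Section~\ref{prelim} contains notation and two local lemmas. Section~\ref{runge} proves the Diophantine result, Proposition~\ref{RR}, which does not involve dynamics. Section~\ref{relations} applies it to orbits. We prove Theorems~\ref{main1} and~\ref{main2} in Section~\ref{proofs}, and Theorem~\ref{main3} and its corollary in Section~\ref{application}.

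\begin{remark}
The $abc$-conjecture predicts that the exceptional set in Corollary~\ref{cor1} is finite, which would give the full open image theorem. We do not prove this; Remark~\ref{limit} explains where the method stops. Also, unlike the conditional theorems of \cite{GNT}, ours concern only polynomials, and only the return of an orbit to its own starting point.
\end{remark}

\section{Preliminaries}\label{prelim}

We use the following notation:
\begin{itemize}
\item $K$ is a number field and $\ell$ is a prime number;
\item $\varphi\in K[x]$ has degree $d>1$, and $\alpha\in K$ is wandering;
\item $S$ is a finite set of finite primes of $K$, outside of which $\alpha$ and the coefficients of $\varphi$ are integral and the leading coefficient of $\varphi$ is a unit;
\item $\fo_M$ is the ring of integers of a number field $M$;
\item for a place $v$ of $M$, the absolute value $|\cdot|_v$ extends a standard one on $\bQ$, and $\delta_v=[M_v:\bQ_v]/[M:\bQ]$;
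\item $h(x)=\sum_v\delta_v\log^+|x|_v$ is the absolute logarithmic height.
\end{itemize}
Enlarging $S$ only strengthens Theorem~\ref{main2}, so the condition on $S$ is harmless. The height of a nonzero polynomial is the projective height of its vector of coefficients. The {\bf size} of an algebraic number is the largest modulus of its complex conjugates.

The canonical height \cite{CS} satisfies $h_\varphi(\alpha)>0$ and
\begin{equation}\label{growth}
h(\varphi^e(\alpha))=d^eh_\varphi(\alpha)+O(1).
\end{equation}
For each place $v$ of $K$ there is an escape radius $B_v\geq1$, equal to $1$ for finite $v\notin S$. That is, if $y\in\overline{K_v}$ and $|y|_v>B_v$, then $|\varphi(y)|_v>|y|_v$ and $\liminf_e d^{-e}\log|\varphi^e(y)|_v>0$. The orbit of $\alpha$ has unbounded height, so it escapes at some place $v_0$. Hence there is a $\lambda\in(0,1]$ such that
\begin{equation}\label{escape}
\log|\varphi^e(\alpha)|_{v_0}\geq\lambda\, h(\varphi^e(\alpha))\quad\text{for all large $e$.}
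\end{equation}
On the other hand, an iterated preimage $\rho$ of $\alpha$ has absolute value at most $\max(B_v,|\alpha|_v)$ at every place above $v$. So there is a positive integer $b$ such that, for all such $\rho$,
\begin{equation}\label{bounded}
\text{$b\rho$ is an algebraic integer and $\rho$ has size at most $b$.}
\end{equation}
Note that \eqref{bounded} implies $h(\rho)\le2\log b$.

The first lemma is the well-known rigid divisibility of critical orbits \cite{Stoll, Rice}.

\begin{lemma}\label{rigid}
Suppose that $\alpha=0$ and $\varphi'(0)=0$, and let $\fp\notin S$. Then all the nonzero numbers $v_\fp(\varphi^e(0))$, for $e\geq1$, are equal. Moreover $v_\fp(\Phi_n(0))$ equals $v_\fp(\varphi^n(0))$ if $\fp$ is a primitive prime divisor of $\varphi^n(0)$, and it is zero otherwise.
\end{lemma}
\begin{proof}
We may assume that $0$ is periodic modulo $\fp$, say of exact period $k$. Then $v_\fp(\varphi^e(0))=0$ unless $k\mid e$. For $\fp$-integral $y$ we have $\varphi^k(y)\equiv\varphi^k(0)\pmod{y^2}$. By induction, $v_\fp(\varphi^e(0))=v_\fp(\varphi^k(0))$ whenever $k\mid e$. M\"obius inversion gives the second assertion.
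\end{proof}

The second lemma lets us replace $\alpha$ by a preimage.

\begin{lemma}\label{lift}
Let $\varphi^j(\gamma)=\alpha$. Let $\fq$ be a prime of $K(\gamma)$, not above $S$, at which $(\varphi^j)'(\gamma)$ is a unit. Then one of the following holds:
\begin{enumerate}
\item[(a)] $v_\fq(\varphi^e(\gamma)-\gamma)=0$ for all $e\geq1$;
\item[(b)] $v_\fq(\varphi^e(\gamma)-\gamma)=v_\fq(\varphi^e(\alpha)-\alpha)$ for all $e\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The point $\gamma$ is $\fq$-integral. If (a) fails, then $\gamma$ is periodic modulo $\fq$, say of exact period $k$, and $\alpha$ lies on the same cycle. Both sides of (b) vanish when $k\nmid e$. When $k\mid e$, the quotient
\[ \frac{\varphi^e(\alpha)-\alpha}{\varphi^e(\gamma)-\gamma}=\frac{\varphi^j(\varphi^e(\gamma))-\varphi^j(\gamma)}{\varphi^e(\gamma)-\gamma} \]
is congruent to $(\varphi^j)'(\gamma)$ modulo $\fq$, so it is a unit.
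\end{proof}

Lastly, we recall that uniformly for positive integers $k\le N^2$,
\begin{equation}\label{rankin}
\#\{a\le N:\text{every prime factor of $a$ divides $k$}\}\le N^{o(1)}.
\end{equation}
Indeed, for any $\eta>0$ the left side is at most $N^\eta\prod_{p\mid k}(1-p^{-\eta})^{-1}=O_\eta(N^\eta k^\eta)$. In particular, the number $\sigma_0(n)$ of divisors of an integer $n\le N$ is at most $N^{o(1)}$.

\section{Roth--Runge for number fields}\label{runge}

Let $T=(T_1,\dots,T_R)$ be variables and let $d_1,\dots,d_R$ be positive integers. The {\bf index} at $\tau$ of a power series in $T-\tau$, with respect to $(d_i)$, is the least value of $\sum k_i/d_i$ for which $(T-\tau)^\bk$ has a nonzero coefficient. The zero series has infinite index. The index of a product is at least the index of each factor. We write $|\bk|=\sum k_i$.

We will use Evertse's sharp form of Roth's lemma \cite[Theorem 3]{Evertse}.

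\begin{lemma}\label{roth}
Let $R\geq2$ and $0<\eta\le1$, and suppose that $d_i/d_{i+1}\geq2R^3/\eta$ for $i<R$. Let $F\in\overline{\bQ}[T]$ be nonzero, of degree at most $d_i$ in $T_i$. If $\tau\in\overline{\bQ}^R$ satisfies
\[ d_i\,h(\tau_i)>(3R^3/\eta)^R\,\big(h(F)+4d_1\big)\quad\text{for all $i$,} \]
then the index of $F$ at $\tau$ with respect to $(d_i)$ is less than $\eta$.
\end{lemma}

Evertse uses heights $H$ with Euclidean norms at the infinite places, and his last factor is $\log H(F)+\sum d_i$. The version above follows because $\log H(\tau_i)\geq h(\tau_i)$, $\log H(F)\le h(F)+\sum d_i$, and $\sum d_i\le2d_1$.

We will also use Siegel's lemma \cite[Chapter I, \S2]{Lang}. Consider a homogeneous linear system in $u$ unknowns, with at most $u/2$ equations, whose coefficients lie in $\fo_M$ and have size at most $A\geq1$. Then there is a nonzero solution in $\fo_M$ of size at most $c_MuA$, where $c_M$ depends only on $M$.

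Let $Z$ be a finite set of nonzero algebraic numbers. For a function $w:\{1,\dots,R\}\times Z\to\bF_\ell$, with values represented in $\{0,\dots,\ell-1\}$, put
\[ g_w(T)=\prod_{i=1}^R\prod_{\rho\in Z}(1-\rho T_i)^{w(i,\rho)}. \]

\begin{proposition}\label{RR}
Fix $K$, a place $v_0$ of $K$, a prime $\ell$, a positive integer $b$, and $\lambda\in(0,1]$. There is a constant $C_0\geq2$ with the following property.

Let $M$ be a finite extension of $K$ containing the $\ell$-th roots of unity. Let $Z\subset M^*$ be a set of $z$ elements, each satisfying \eqref{bounded}. Let $R\geq2$, and let $W$ be an $\bF_\ell$-vector space of functions $\{1,\dots,R\}\times Z\to\bF_\ell$ whose cardinality $Q$ satisfies
\begin{equation}\label{many}
Q\geq C_0^R\,[M:K].
\end{equation}
Put $\Omega=C_0R^3Qz$. Let $x_1,\dots,x_R\in K$ have heights $h_i=h(x_i)$ such that
\begin{equation}\label{gaps}
\log|x_i|_{v_0}\geq\lambda h_i,\qquad h_1\geq\Omega^{R+1},\qquad h_{i+1}\geq\Omega h_i.
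\end{equation}
Then for some $w\in W$, the number $g_w(1/x_1,\dots,1/x_R)$ is not an $\ell$-th power in $M$.
\end{proposition}

\begin{proof}
The constants $c_1,c_2,\dots$ below depend only on $K$, $\ell$, $b$, and $\lambda$. We take $C_0$ large in terms of them; note that $h_1\geq C_0$. Put $\tau_i=1/x_i$. Since $h_i>h(\rho)$, we have $1-\rho\tau_i\neq0$ for all $\rho\in Z$. Suppose, for a contradiction, that for each $w\in W$ there is a $y_w\in M^*$ with $y_w^\ell=g_w(\tau)$.

Let $D$ be large in terms of all the data, including $M$, $W$, and the $x_i$. Put $D_i=\lfloor D/h_i\rfloor$. Then
\[ D/2\le D_ih_i\le D,\qquad D_i/D_{i+1}\geq\Omega/2,\qquad \textstyle\sum_i D_i\le2D_1. \]
Any quantity that is $O(\log D)$ as $D\to\infty$ may be assumed smaller than $D_1$. Put $\kappa=16[K:\bQ]/\lambda$.

\smallskip
{\it Step 1: the auxiliary function.} Let
\[ G_w(T)=\prod_{i,\rho}(1-\rho T_i)^{w(i,\rho)/\ell}\in M[[T]] \]
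be given by the binomial series. For integers $a$, the numbers $\ell^{2n}\binom{a/\ell}{n}$ are integers. So the coefficient of $T^\bn$ in $G_w$ becomes integral after multiplication by $(\ell^2b)^{|\bn|}$. By Cauchy's estimate on $|T_i|=1/(2b)$, its size is at most $2^{Rz}(2b)^{|\bn|}$. Thus at every place it has absolute value at most $2^{Rz}c_1^{|\bn|}$, where $c_1=2\ell^2b$. We may assume that
\begin{equation}\label{small}
\exp(\lambda h_1/2)\geq4c_1.
\end{equation}
Then $G_w$ converges near $\tau$ at each place $v$ of $M$ above $v_0$. So there is an $\ell$-th root of unity $\zeta_{v,w}\in M$ with $y_w=\zeta_{v,w}G_w(\tau)$ in $M_v$.

We seek polynomials $P_w\in\fo_M[T]$, not all zero and of degree at most $D_i$ in $T_i$, such that for every $v\mid v_0$ the series
\[ F_v=\sum_{w\in W}\zeta_{v,w}P_wG_w\in M[[T]] \]
has index at least $\kappa R$ at the origin with respect to $(D_i)$. The number of $\bn$ with $\sum n_i/D_i<\kappa R$ is asymptotic to $\frac{(\kappa R)^R}{R!}\prod D_i$, so it is at most $(3\kappa)^R\prod D_i$. We therefore have at most $[M:K](3\kappa)^R\prod D_i$ linear equations in at least $Q\prod D_i$ unknowns. By \eqref{many}, there are at least twice as many unknowns as equations.

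Each $\bn$ that occurs has $|\bn|\le\kappa RD_1$. After clearing denominators, the coefficients of the system thus have size at most $2^{Rz}c_1^{2\kappa RD_1}$. Siegel's lemma gives a solution in which all coefficients of the $P_w$ have size at most $\exp(c_2RD_1)$.

\smallskip
{\it Step 2: a nonzero Taylor coefficient at $\tau$.} Put $U=T-\tau$ and $u_{i,\rho}=\rho/(1-\rho\tau_i)$. Define elements of $M[[U]]$ by
\[ H_w=y_w\prod_{i,\rho}(1-u_{i,\rho}U_i)^{w(i,\rho)/\ell},\qquad \Psi=\sum_{w\in W}P_wH_w. \]
Then $H_w^\ell=g_w(T)$. The polynomials $1-\rho T_i$ are pairwise non-associate irreducibles, so $w\mapsto g_w$ embeds $W$ in $M(T)^*/M(T)^{*\ell}$. By Kummer theory, the $H_w$ form a basis of a Galois extension of $M(T)$ of degree $Q$. Its automorphisms are $H_w\mapsto\chi(w)H_w$, where $\chi$ runs over the characters of $W$. Hence $\Psi\neq0$. Since $\Psi$ is integral over $M[T]$, its norm
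\[ \cN=\prod_\chi\ \sum_{w\in W}\chi(w)P_wH_w \]
is a nonzero element of $M[T]$.

Each $b^{Rz}H_w$ is integral over $\fo_M[T]$, so $b^{RzQ}\cN\in\fo_M[T]$. Fix a complex embedding of $M$ and a complex point $T$. The value of $\cN$ there is a product of $Q$ numbers, each of modulus at most $\sum_w|P_w(T)|\,|g_w(T)|^{1/\ell}$. Letting $T_i\to\infty$ bounds the degrees of $\cN$, and Cauchy's estimate on the unit torus bounds its coefficients. We obtain
\[ \deg_{T_i}\cN\le Q(D_i+z)\le2QD_i,\qquad h(\cN)\le2c_2RQD_1. \]

We apply Lemma~\ref{roth} with $d_i=2QD_i$ and $\eta=1/(2Qz)$. Its hypotheses hold because $D_i/D_{i+1}\geq\Omega/2\geq4R^3Qz$ and
\[ d_ih_i\geq QD\geq QD_1\Omega^{R+1}>(6R^3Qz)^R(2c_2R+8)QD_1. \]
So $\cN$ has index less than $2Q\eta=1/z$ at $\tau$ with respect to $(D_i)$. The same is true of $\Psi$, which divides $\cN$ in $M[[U]]$. Thus the coefficient $\xi\in M$ of some monomial $U^\bk$ in $\Psi$ is nonzero, where $\sum k_i/D_i<1/z$. In particular,
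\begin{equation}\label{kbound}
|\bk|\le D_1,\qquad\sum_ik_ih_i\le D/z.
\end{equation}

\smallskip
{\it Step 3: the places not above $v_0$.} For a place $v$ of $M$, put
\[ A_{i,v}=\max\big(1,\max_{\rho\in Z}|u_{i,\rho}|_v\big). \]
The coefficients of $P_w(\tau+U)$ have absolute value at most $\prod_i\max(1,|\tau_i|_v)^{D_i}$, times an extra factor $\exp(c_2RD_1)\prod_i(D_i+1)2^{D_i}$ when $v$ is infinite. For $\bk'\le\bk$, the coefficient of $U^{\bk'}$ in $H_w$ has absolute value at most $|y_w|_v\prod_iA_{i,v}^{k_i}$, times $2^{Rz+|\bk|}$ when $v$ is infinite and times $|\ell|_v^{-2|\bk|}$ when $v$ is finite. Since the $y_w$ do not depend on $D$, it follows that
\[ \log|\xi|_v\le\sum_iD_i\log^+|\tau_i|_v+\sum_ik_i\log A_{i,v}+E_v, \]
where $E_v\geq0$ and $\sum_v\delta_vE_v\le c_3RD_1$.

Now $1/u_{i,\rho}=1/\rho-\tau_i$ has height at most $h_i+2\log b+\log2\le2h_i$. Hence $\sum_v\delta_v\log A_{i,v}\le2zh_i$. All terms in our upper bound are nonnegative, so \eqref{kbound} gives
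\begin{equation}\label{away}
\sum_{v\nmid v_0}\delta_v\log|\xi|_v\le RD+2D+c_3RD_1.
\end{equation}

\smallskip
{\it Step 4: the places above $v_0$.} Let $v\mid v_0$. The $v$-adic Taylor expansion of $\zeta_{v,w}G_w$ at $\tau$ is $H_w$, because both series have constant term $y_w$ and $\ell$-th power $g_w$. So the expansion of $F_v$ at $\tau$ is $\Psi$. Writing $F_v=\sum_\bn f_\bn T^\bn$, we have in $M_v$
\[ \xi=\sum_{\bn\geq\bk}f_\bn\binom{\bn}{\bk}\tau^{\bn-\bk},\qquad|f_\bn|_v\le\exp(2c_2RD_1)\,c_1^{|\bn|}. \]
By \eqref{gaps}, \eqref{small}, and \eqref{kbound}, the term indexed by $\bn$ has absolute value at most
\[ 2^{-|\bn|}\exp\Big(2c_2RD_1+D-\frac\lambda2\sum_in_ih_i\Big). \]
If $f_\bn\neq0$, then Step 1 gives $\sum n_ih_i\geq\frac D2\sum n_i/D_i\geq\kappa RD/2$. Summing over $\bn$, we find
\[ \log|\xi|_v\le c_4RD_1+D-4[K:\bQ]RD. \]
The sum of $\delta_v$ over $v\mid v_0$ lies between $1/[K:\bQ]$ and $1$. Therefore
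\begin{equation}\label{near}
\sum_{v\mid v_0}\delta_v\log|\xi|_v\le c_4RD_1+D-4RD.
\end{equation}

Since $D_1\le D/C_0$, we may assume that $(c_3+c_4)D_1\le D$. Adding \eqref{away} and \eqref{near} and using the product formula gives $0\le(3-2R)D$. This is false for $R\geq2$.
\end{proof}

\section{Relations along an orbit}\label{relations}

In this section we assume that $\alpha=0$ and that $0$ is not postcritical. Then for each $j\geq1$, the set $Z_j=\varphi^{-j}(0)$ consists of $d^j$ simple roots of $\varphi^j$. Since $0$ is not periodic, the sets $Z_j$ are pairwise disjoint and do not contain $0$. Implied constants depend only on $K$, $\varphi$, $S$, and $\ell$.

A {\bf relation} is a finitely supported function $c:\bZ_{>0}\to\bF_\ell$ such that
\[ \sum_ec(e)\,v_\fp(\varphi^e(0))=0\ \text{ in $\bF_\ell$, for all $\fp\notin S$.} \]
The relations form a vector space $\cR$. For $\gamma\in Z_j$ we have a homomorphism
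\[ \Pi_\gamma:\cR\longrightarrow K(\gamma)^*/K(\gamma)^{*\ell},\qquad\Pi_\gamma(c)=\prod_e(\varphi^e(\gamma)-\gamma)^{c(e)}. \]
Let $\cR_j$ be the intersection of the kernels of the $\Pi_\gamma$ for $\gamma\in Z_j$.

\begin{lemma}\label{descent}
The codimension of $\cR_j$ in $\cR$ is $O(d^{3j})$.
\end{lemma}
\begin{proof}
Put $m=d^j$. It suffices to show that the image of each $\Pi_\gamma$ has dimension $O(m^2)$. Let $K'=K(\gamma)$, so that $[K':\bQ]=O(m)$. Let $S'$ consist of the primes of $K'$ that lie above $S$ or divide $(\varphi^j)'(\gamma)$. By the chain rule and \eqref{bounded}, the nonzero number $(\varphi^j)'(\gamma)$ has height $O(j)$. Hence $\#S'=O(jm)$.

By Lemma~\ref{lift}, every class in the image of $\Pi_\gamma$ has valuation divisible by $\ell$ at all primes outside $S'$. The group of such classes is an extension of the $\ell$-torsion of the $S'$-class group by the $S'$-units modulo $\ell$-th powers. Its dimension is therefore at most $[K':\bQ]+\#S'+\log_2h_{K'}$, where $h_{K'}$ is the class number.

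Let $\Delta_{K'}$ be the absolute value of the discriminant. Every ideal class contains an integral ideal of norm at most $\Delta_{K'}^{1/2}$, so
\[ h_{K'}\le\Delta_{K'}\,\zeta_{K'}(2)\le2^{[K':\bQ]}\Delta_{K'}. \]
Multiplying a fixed integral basis of $K$ by powers of $b\gamma$ gives a $\bQ$-basis of $K'$ consisting of algebraic integers of size $\exp(O(m))$. By Hadamard's inequality, $\log\Delta_{K'}=O(m^2)$, and the lemma follows.
\end{proof}

We can now show that few relations are supported on a set of well-spaced indices.

\begin{proposition}\label{key}
There is a constant $C\geq2$ with the following property. Let $r\geq1$, $L\geq0$, and $t\geq C(rd^L)^3$ be integers. Let $e_1<\dots<e_R$ be integers such that
\[ R\le rt,\qquad e_1\geq C(rt)^2,\qquad e_{i+1}-e_i\geq Crt. \]
Then the space of relations supported on
\[ I=\{e_i+u:1\le i\le R,\ 0\le u\le L\} \]
has dimension less than $t$.
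\end{proposition}
\begin{proof}
Suppose that $\cV$ is a space of relations of dimension $t$ supported on $I$. Then $t\le R(L+1)$, which forces $R\geq2$. The blocks $[e_i,e_i+L]$ are disjoint. Let $v_0$, $\lambda$, and $b$ be as in Section~\ref{prelim}, and let $C_0$ be given by Proposition~\ref{RR}.

Choose the least $j\geq1$ for which $m=d^j$ satisfies
\begin{equation}\label{choosem}
(m-1)\log\ell\geq2r(1+\log C_0).
\end{equation}
Then $m=O(r)$. By Lemma~\ref{descent}, the space $\cV'=\cV\cap\cR_j$ has dimension at least $t/2$ when $C$ is large.

Let $Z=Z_j\cup\dots\cup Z_{j+L}$, and let $M$ be generated over $K$ by $Z$ and the $\ell$-th roots of unity. Then $z=\#Z\le2md^L=O(rd^L)$ and $[M:K]\le\ell\cdot z!$. So for large $C$ we have
\begin{equation}\label{degM}
\log[M:K]\le t.
\end{equation}

Put $x_i=\varphi^{e_i-j}(0)$ and $\tau_i=1/x_i$. Let $a_u$ be the leading coefficient of $\varphi^u$. For $\gamma\in Z_j$ and $0\le u\le L$, we have
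\begin{equation}\label{factor}
\varphi^{e_i+u}(\gamma)-\gamma=\varphi^u(x_i)-\gamma=a_ux_i^{d^u}\prod_{\varphi^u(\rho)=\gamma}(1-\rho\tau_i).
\end{equation}
Let $Y$ be the space of functions $\psi:Z_j\to\bF_\ell$ whose values sum to zero. To $c\in\cV'$ and $\psi\in Y$ we attach the function
\[ w(i,\rho)=c(e_i+u)\,\psi(\varphi^u(\rho))\qquad\text{for $\rho\in Z_{j+u}$.} \]
This defines a linear map on $\cV'\otimes Y$. The map is injective, because it is pullback along the surjection $(i,\rho)\mapsto(e_i+u,\varphi^u(\rho))$ from $\{1,\dots,R\}\times Z$ onto $I\times Z_j$. Let $W$ be its image and let $Q=\#W$.

The factor $a_ux_i^{d^u}$ in \eqref{factor} does not depend on $\gamma$, and $\sum_\gamma\psi(\gamma)=0$. So for $w$ as above,
\[ g_w(\tau)=\prod_{\gamma\in Z_j}\Pi_\gamma(c)^{\psi(\gamma)}=1\quad\text{in $M^*/M^{*\ell}$.} \]
These $w$ span $W$. Hence $g_w(\tau)$ is an $\ell$-th power in $M$ for every $w\in W$.

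It remains to check the hypotheses of Proposition~\ref{RR}. By \eqref{choosem} and \eqref{degM},
\[ \log Q\geq\frac t2(m-1)\log\ell\geq rt\log C_0+rt\geq R\log C_0+\log[M:K], \]
which is \eqref{many}. In the other direction, $\log Q\le tm\log\ell$. So $\Omega=C_0R^3Qz$ satisfies $\log\Omega=O(rt)$ and $(R+1)\log\Omega=O((rt)^2)$. We have $j=O(r)$, and \eqref{growth} gives
\[ \log h(x_i)=(e_i-j)\log d+O(1). \]
Together with \eqref{escape}, this shows that \eqref{gaps} holds when $C$ is large. Proposition~\ref{RR} now gives a contradiction.
\end{proof}

\section{Proofs of main theorems}\label{proofs}

Each exceptional $n$ will give a relation supported on the divisors of $n$. To use Proposition~\ref{key}, we need many exceptional $n$ whose divisors, taken together, are mostly large and well spaced. The next lemma finds them by selecting primes at random, in the manner of dependent random choice \cite{FS}.

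\begin{lemma}\label{select}
Fix $0<\epsilon<1/4$, let $N$ be sufficiently large, and put $t=\lceil N^\epsilon\rceil$ and $\Delta=t^{1+\epsilon}$. Let $E\subseteq\{1,\dots,N\}$ have at least $4tN^{1/2+\epsilon}$ elements. Then there are a subset $E'\subseteq E$ with $2t$ elements and a set $X$ with at most $t$ elements such that the divisors of members of $E'$ lying outside $X$ all exceed $\Delta^2$ and differ pairwise by more than $\Delta$.
\end{lemma}
\begin{proof}
Put $\theta=1/2+\epsilon$. Select each prime $p\le N$ independently with probability $p^{-\theta}$. Let $A$ be the set of positive integers up to $N$ all of whose prime factors are selected. Then $A$ is closed under taking divisors, and each $n\le N$ lies in $A$ with probability at least $N^{-\theta}$. Let $\nu$ be the least number of elements that must be deleted from $A$ so that the rest exceed $\Delta^2$ and differ pairwise by more than $\Delta$.

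Fix $n\le N$ and condition on the event $n\in A$. Let $q(a)$ be the product of the primes that divide $a$ but not $n$. The conditional probability that a given $a\le N$ lies in $A$ is $q(a)^{-\theta}$. By \eqref{rankin}, the function $q$ takes each value at most $N^{o(1)}$ times on $\{1,\dots,N\}$, uniformly in $n$.

To bound $\nu$, first delete every $a\in A$ with $q(a)\le\Delta^2$. This removes all $a\le\Delta^2$. The expected number of these deletions is at most
\[ N^{o(1)}\sum_{k\le\Delta^2}k^{-\theta}\le N^{o(1)}\Delta^{1-2\epsilon}. \]
Next delete one member of each remaining pair $\{a,a'\}$ with $0<|a-a'|\le\Delta$. The conditional probability that $a$ and $a'$ both lie in $A$ is
\[ q(aa')^{-\theta}\le\gcd(a,a')\,q(a)^{-\theta}q(a')^{-\theta}\le\tfrac12\gcd(a,a')\big(q(a)^{-2\theta}+q(a')^{-2\theta}\big). \]
Also $\sum_{1\le u\le\Delta}\gcd(a,u)\le\Delta\,\sigma_0(a)$. So the expected number of deletions of the second kind is at most
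\[ \Delta\sum_{\substack{a\le N\\ q(a)>\Delta^2}}\sigma_0(a)\,q(a)^{-2\theta}\le N^{o(1)}\Delta\sum_{k>\Delta^2}k^{-2\theta}\le N^{o(1)}\Delta^{1-4\epsilon}. \]
Since $\Delta^{1-2\epsilon}\le t^{1-\epsilon}\le tN^{-\epsilon^2}$, the conditional expectation of $\nu$ is at most $t/2$ for large $N$. By Markov's inequality, $\nu\le t$ with conditional probability at least $1/2$.

Summing over $n\in E$ gives
\[ \sum_{n\in E}\Pr(n\in A\text{ and }\nu\le t)\geq\tfrac12N^{-\theta}\,\#E\geq2t. \]
So for some selection of primes we have both $\nu\le t$ and $\#(E\cap A)\geq2t$. Take $E'$ inside $E\cap A$, and let $X$ be a set of $\nu$ deleted elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $E$ be the set of $n$ such that $\ell\mid v_\fp(\Phi_n(\alpha))$ for all $\fp\notin S$. We must show that $E$ is sparse.

We first reduce to the setting of Section~\ref{relations}. Since $\alpha$ is not periodic, the orbit of each critical point passes through $\alpha$ at most once. So only finitely many iterated preimages of $\alpha$ are postcritical. As $\varphi$ is not dynamically ramified over $\alpha$, some $\varphi^j(x)-\alpha$ has a simple root $\gamma$ that is not postcritical. Let $S'$ be the set of primes of $K(\gamma)$ that lie above $S$ or divide $(\varphi^j)'(\gamma)$. By Lemma~\ref{lift}, we have $\ell\mid v_\fq(\Phi_n(\gamma))$ for all $n\in E$ and all $\fq\notin S'$. We may therefore replace $(K,\alpha,S)$ by $(K(\gamma),\gamma,S')$. Conjugating by a translation does not change the dynatomic values, so we may also assume that $\alpha=0$.

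For $n\in E$, define $c_n(e)=\mu(n/e)$ if $e\mid n$, and $c_n(e)=0$ otherwise. Then $c_n$ is a relation. The largest element of its support is $n$, so the $c_n$ are linearly independent. Let $C$ be as in Proposition~\ref{key}.

\smallskip
{\it Property} (i). Fix $0<\epsilon<1/4$, let $N$ be large, and let $t$ and $\Delta$ be as in Lemma~\ref{select}. Suppose that $E$ has at least $4tN^{1/2+\epsilon}$ elements up to $N$, and take $E'$ and $X$ from that lemma. Let $e_1<\dots<e_R$ be the divisors of members of $E'$ that lie outside $X$. The $c_n$ with $n\in E'$ span a space of dimension $2t$. Its elements that vanish on $X$ form a space of dimension at least $t$, supported on $\{e_1,\dots,e_R\}$.

Put $r=2\max_{n\le N}\sigma_0(n)$, so that $R\le rt$ and $r\le N^{o(1)}$. For large $N$ we have
\[ t\geq Cr^3,\qquad\Delta\geq Crt,\qquad\Delta^2\geq C(rt)^2. \]
This contradicts Proposition~\ref{key} with $L=0$. Hence $E$ has $O(N^{1/2+2\epsilon})$ elements up to $N$.

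\smallskip
{\it Property} (ii). Suppose that infinitely many $n\in E$ have at most $s$ distinct prime factors. For these $n$, the support of $c_n$ has at most $2^s$ elements. Pass to an infinite increasing sequence along which it has a fixed number $k$ of elements, say $u_1(n)<\dots<u_k(n)=n$. Put $u_0(n)=0$. After passing to a subsequence, each difference $u_i(n)-u_{i-1}(n)$ is either constant or tends to infinity. Let $L$ be the sum of the constant differences.

The support of $c_n$ is then covered by $[1,L]$ and at most $k$ intervals $[e,e+L]$. The left endpoints $e$ of these intervals tend to infinity with $n$, and so do the distances between them. Put $r=2k$ and fix an integer $t\geq\max(L,C(rd^L)^3)$. Choose $2t$ terms of the sequence, the first very large and each very large compared with the one before. We can arrange in this way that all their left endpoints exceed $C(rt)^2$ and differ pairwise by at least $Crt$. There are at most $2tk=rt$ endpoints in all.

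In the span of the $2t$ corresponding relations, those that vanish on $[1,L]$ form a space of dimension at least $2t-L\geq t$. This again contradicts Proposition~\ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Apply Theorem~\ref{main2} with $\alpha=0$ and with $S$ as in Section~\ref{prelim}. For $n$ outside a sparse set, there is a prime $\fp\notin S$ with $\ell\nmid v_\fp(\Phi_n(0))$. By Lemma~\ref{rigid}, $\fp$ is a primitive prime divisor of $\varphi^n(0)$, and $v_\fp(\varphi^n(0))=v_\fp(\Phi_n(0))$.
\end{proof}

\begin{remark}\label{limit}
An exceptional $n$ with $s$ distinct prime factors contributes up to $2^s$ variables. To satisfy \eqref{many}, we must then descend to a level with at least a constant times $2^s$ preimages. The number of exceptional $n$ needed to cancel the units and ideal classes at that level grows with $s$. So the argument cannot exclude a very thin infinite sequence of exceptional $n$ along which $s\to\infty$.
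\end{remark}

\section{An application to iterated Galois groups}\label{application}

Let $\varphi(x)=x^d+c$, and suppose that $0$ is wandering. Since $0$ is the only finite critical point, neither $0$ nor any of its iterated preimages is postcritical. As before, let $Z_k=\varphi^{-k}(0)$, so that $K_k=K(Z_k)$.

We will use the following observation. Suppose that $c$ is $\fp$-integral and that $\fp\nmid d\,\varphi(0)\cdots\varphi^k(0)$. Then for each $\beta\in Z_k$, the number
\begin{equation}\label{deriv}
(\varphi^k)'(\beta)=d^k\prod_{i=0}^{k-1}\varphi^i(\beta)^{d-1}
\end{equation}
is a unit at every prime above $\fp$, since $\varphi^i(\beta)\equiv0$ would imply $\varphi^{k-i}(0)\equiv0$. Thus $\varphi^k$ is separable modulo $\fp$, and $\fp$ is unramified in $K_k$.

\begin{proof}[Proof of Theorem \ref{main3}]
The number of Galois orbits on $Z_k$ is nondecreasing and bounded, so it is constant from some level $j\geq1$ onward. Consequently, for $n>j$, all points of $Z_{n-1}$ above a given $\gamma\in Z_j$ are conjugate over $K$.

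Let $S$ consist of the primes at which $c$ is not integral and those dividing $d\,\varphi(0)\cdots\varphi^j(0)$. For each $\gamma\in Z_j$ and each prime $\ell\mid d$, apply Theorem~\ref{main2} to the point $\gamma$, the field $K(\gamma)$, and the primes above $S$. The union $E$ of the resulting exceptional sets is sparse. Fix $n>j$ with $n\notin E$.

We claim that for each prime $\ell\mid d$ and each $\beta\in Z_{n-1}$, there is a prime $\fP$ of $K_{n-1}$ such that
\begin{equation}\label{isolate}
\ell\nmid v_\fP(\beta-c),\qquad v_\fP(\beta'-c)=0\ \text{ for all $\beta'\in Z_{n-1}$ with $\beta'\neq\beta$.}
\end{equation}
By conjugation, it is enough to prove this for one $\beta$ above each $\gamma\in Z_j$.

Choose a prime $\fq$ of $K(\gamma)$, lying above some $\fp\notin S$, with $\ell\nmid v_\fq(\Phi_n(\gamma))$. Lemma~\ref{lift} applies by \eqref{deriv}, and alternative (b) must hold. Hence $\ell\nmid v_\fp(\Phi_n(0))$. By Lemma~\ref{rigid}, $\fp$ is a primitive prime divisor of $\varphi^n(0)$ and $\ell\nmid v_\fp(\varphi^n(0))$.

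Let $\fP$ be a prime of $K_{n-1}$ above $\fq$. By the observation above, $\fP$ is unramified over $\fp$, and the points of $Z_{n-1}$ are distinct modulo $\fP$. Since
\[ \varphi^n(0)=\varphi^{n-1}(c)=\prod_{\beta\in Z_{n-1}}(c-\beta), \]
exactly one $\beta$ is congruent to $c$ modulo $\fP$. For this $\beta$ we have $v_\fP(\beta-c)=v_\fp(\varphi^n(0))$, so \eqref{isolate} holds. Alternative (b) also shows that $\fP$ divides
\[ \varphi^n(\gamma)-\gamma=\varphi^{n-1-j}(c)-\gamma=\prod_{\varphi^{n-1-j}(\beta')=\gamma}(c-\beta'). \]
Therefore $\beta$ lies above $\gamma$, and the claim is proved.

The field $K_{n-1}$ contains the $d$-th roots of unity, and $K_n$ is obtained from it by adjoining $d$-th roots of the $d^{n-1}$ numbers $\beta-c$. Suppose that $\prod_\beta(\beta-c)^{k_\beta}$ is a $d$-th power in $K_{n-1}$. By \eqref{isolate}, each $k_\beta$ is divisible by the $\ell$-part of $d$ for every $\ell\mid d$, and hence by $d$. Kummer theory now gives $\Gal(K_n/K_{n-1})\cong(\bZ/d\bZ)^{d^{n-1}}$.
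\end{proof}

The following criterion for eventual stability is known (see \cite{HJM, JL}). We include the short proof.

\begin{lemma}\label{stable}
Let $\varphi(x)=x^d+c$ with $0$ wandering. Suppose that $c$ is $\fp$-integral and that $\varphi^k(x)\equiv x^{d^k}\pmod\fp$ for some $k\geq1$. Then $\varphi$ is eventually stable. In particular, this holds if $v_\fp(c)>0$ for some $\fp$.
\end{lemma}
\begin{proof}
Each monic irreducible factor of $\varphi^{kn}$ is $\fp$-integral and reduces to a power of $x$. So the number of factors is at most $v_\fp(\varphi^{kn}(0))$, which equals $v_\fp(\varphi^k(0))$ by Lemma~\ref{rigid}. The number of factors of $\varphi^n$ is nondecreasing in $n$, so it is bounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
For $a\neq0,-1,-2$, the orbit of $0$ under $\varphi(x)=x^2+a$ tends to infinity. If $|a|\geq2$, then Lemma~\ref{stable} applies at any prime dividing $a$. If $a=1$, it applies at the prime $2$ with $k=2$, since $\varphi^2(x)=x^4+2x^2+2$. In either case the conclusion follows from Theorem~\ref{main3}.
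\end{proof}

\end{document}
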